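# Explicit optimal dimension expanders

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all n, b, c and every field with more than (n+1)c elements, we write down n Hankel matrices of size b×c that expand subspaces exactly as well as generic matrices. Over an algebraically closed field, no n matrices of that size do better, for any subspace dimension. In particular, we obtain explicit dimension expanders of every degree n ≥ 3 with expansion n−1−ε. As applications, we construct polynomial-size hitting sets for noncommutative rank in every characteristic, and we compute partially commutative rank with an exponent linear in the number of commuting groups of variables. The construction has a structure resembling the dual systems that Mai, Speicher and Yin used to realize the free field.

## 1. Introduction

For linear maps Y₁,…,Yₙ: Fᶜ → Fᵇ and a subspace U ⊆ Fᶜ, write Y(U) = Y₁U+⋯+YₙU. When b = c, the tuple is an *(η,β)-dimension expander of degree n* if dim Y(U) ≥ β dim U whenever dim U ≤ ηc. Generic tuples are excellent expanders. In 2004 Wigderson asked for explicit ones (see [LZ]). We solve the optimal form of this problem, which is to match the generic parameters explicitly.

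### Previous results

- Lubotzky and Zelmanov [LZ] obtained constant degree and some β > 1 in characteristic zero. Bourgain and Yehudayoff [BY] did so over every field.
- Forbes and Guruswami [FG] obtained β = Ω(√n) over large fields.
- Guruswami, Resch and Xing [GRX] obtained β = (1−ε)n and η = (1−ε)/n over finite fields of size Ω(c), with the degree n large in terms of ε. To my knowledge this is the best previous explicit result for square maps.
- A recent preprint of OpenAI [OAI] constructs n maps over ℚ((t)) into a larger space, with b−c = 2n³B. They expand subspaces of dimension at most B by a factor greater than n−1.
- Reineke [Re] determined the optimal parameters over algebraically closed fields. His proof uses generic quiver representations and is not constructive.

### New results

Let |F| > (n+1)c, and choose q ∈ F^× of multiplicative order at least (n+1)c, possibly infinite. In characteristic zero, take q = 2. In general, q can be found by testing at most ((n+1)c)² nonzero elements. Cut a geometric progression into n consecutive blocks

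$$I_j=\{q^e:(j-1)c\le e<jc\},\qquad 1\le j\le n.$$

Identify Fᶜ with the polynomials of degree less than c, and define

$$X_j u=\Big(\sum_{x\in I_j}x^i\,u(x)\Big)_{i=1}^{b}. \tag{1}$$

Thus X_j is a Hankel matrix of power sums of I_j.

**Theorem 1.** Let K be any extension of F. Let U ⊆ Kᶜ have dimension k, and put ℓ = dim X(U). Then

$$(nk-\ell)(b-\ell)\le k(c-k).$$

The left side is the codimension of the b×nk matrices of rank at most ℓ. The right side is the dimension of the Grassmannian. So the inequality is exactly what a parameter count predicts for generic matrices.

**Theorem 2.** Let K ⊇ F be algebraically closed. For every n-tuple Y of b×c matrices over K and every k ≤ c,

$$\min_{\dim U=k}\dim Y(U)\ \le\ \min_{\dim U=k}\dim X(U).$$

**Corollary 3.**

(a) Let b = c, β ≥ 1 and βη < 1. Then X is an (η,β)-dimension expander whenever

$$n\ge\beta+\frac{1-\eta}{1-\beta\eta}.$$

(b) If k = dim U < b/n, then

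$$\dim X(U)\ge\Big(n-\frac{c}{b-nk}\Big)k.$$

(c) If F is finite and F₀ is a subfield, then (b) also holds for F₀-subspaces U ⊆ Fᶜ, with k and dim X(U) measured over F₀.

For example, three square matrices expand every subspace of at most half the dimension by the factor (5−√5)/2 ≈ 1.38.

For b = c and any n ≥ 3, part (b) gives

$$\beta=n-1-\varepsilon\quad\text{at}\quad\eta=\frac{\varepsilon}{(1+\varepsilon)n}.$$

At η = (1−ε)/n it gives β = n−1/ε. The loss εn in [GRX] is thus replaced by a loss independent of n.

Two limitations should be noted. Theorem 2 asserts optimality only over algebraically closed fields. Over a fixed small field such as 𝔽₂, part (c) keeps the expansion n−1−ε, but it reduces η by the factor [F:F₀] = O(log(nc)).

### An application

Let A = A₀ + Σ A_{ij}x_{ij}, with i ≤ r and j ≤ n, be an N×N linear matrix over a field K. A *substitution* of size E = e₁⋯e_r replaces each x_{ij} by an e_i×e_i matrix over an extension of K, acting on the i-th factor of a tensor product. Let ρ(A) be the supremum of rank/E over all substitutions.

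For r = 1, this is the noncommutative rank, that is, the rank over the free field. For general r, it is the partially commutative rank studied in [ACM].

**Theorem 4.** Choose d ∈ {nN²+1, nN²+2} nonzero in F, and suppose |F| > (n+2)d. With poly(n,N) field operations one can construct

$$G_1,\dots,G_n\in M_d(F[\alpha,\tau,z]),$$

of degree less than d in each variable, with the following property. For every r and every A as above, over any extension of F, the substitution x_{ij} ↦ G_j(α_i,τ_i,z) has rank exactly ρ(A)dʳ. Consequently:

(a) For r = 1 and any set Σ of Nd² field elements, some tuple G(ξ) with ξ ∈ Σ³ gives rank ρ(A)d.

(b) The rank ρ(A) can be computed deterministically with (2nN)^{O(r)} field operations.

As usual, a small finite field is first replaced by an extension of logarithmic degree.

Part (a) answers the hitting-set question of Garg, Gurvits, Oliveira and Wigderson [GGOW] in every characteristic. Over ℚ it was answered in [OAI], using a characteristic-zero Wronskian and matrices of dimension at least of order n³N². A related recent result is that noncommutative rank is in NC [CGGRT].

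Part (b) improves the algorithm of Arvind, Chatterjee and Mukhopadhyay [ACM], whose exponent is 2^{O(r log r)}.

### Relation to earlier methods

Mai, Speicher and Yin [MSY] prove that certain operators make every full linear matrix invertible. They convert kernel vectors with independent components into a linear relation with finite-rank coefficients. They then exclude such relations using a *dual system* in the sense of Voiculescu: operators D_i such that [X_j,D_i] is δ_{ij} times a rank-one operator.

A failure of expansion is also a finite-rank relation, namely ΣX_jT_j = 0 with every T_j taking values in U. The maps (1) have an analogous dual structure. Put a_j = q^{jc} and σu(t) = u(qt), and let

$$B_j(h,u)=\sum_{x\in I_1\cup\dots\cup I_j}x\,h(x)u(x)$$

be the bilinear form of X₁+⋯+X_j. Telescoping gives

$$qB_j(\sigma h,\sigma u)-B_j(h,u)=a_jh(a_j)u(a_j)-h(1)u(1). \tag{2}$$

For i ≥ 1, multiply u by the Lagrange polynomial of a_i among a₀,…,aₙ. The right side then becomes δ_{ij} times a rank-one form.

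In finite dimensions relations do exist, so we must count them. Where [MSY] use a trace pairing, we use a determinant, in which the telescoping (2) cancels most of the poles.

That determinant is the Casoratian, or folded Wronskian, used for subspace designs in [GK]. Counting its zeros and poles is a q-analogue of the classical use of Fuchs' relation in Padé approximation. The proof of Theorem 2 follows an idea of Eisenbud and Harris [EH]. For r = 1, the passage from expansion to hitting sets follows [OAI] and uses the division-algebra rounding of [IQS].

## 2. The main inequality

The degree of a rational function is the degree of its numerator minus that of its denominator. For g₁,…,g_s ∈ K(t), put

$$\operatorname{Cas}(g_1,\dots,g_s)=\det\big(g_i(q^mt)\big)_{1\le i\le s,\ 0\le m<s}.$$

An invertible K-linear change of the g_i multiplies Cas by a nonzero constant. By Gaussian elimination, a finite-dimensional subspace of K(t) has a basis with distinct degrees. It also has a basis with distinct orders at 0.

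**Lemma 5.** If the g_i are nonzero polynomials of distinct degrees less than (n+1)c, then Cas(g₁,…,g_s) is nonzero and has degree Σ deg g_i.

*Proof.* The degree is at most Σ deg g_i. The coefficient in that degree is the product of the leading coefficients and the Vandermonde determinant of the elements q^{deg g_i}. These elements are distinct by the choice of q. ∎

Let U ⊆ K[t]_{<c} have dimension k, with a basis f₁,…,f_k of distinct degrees. Define

$$|U|=\sum_i\deg f_i-\binom k2.$$

Then |U| ≤ k(c−k). A *relation on U* is a tuple (u₁,…,uₙ) ∈ Uⁿ with ΣX_ju_j = 0.

**Proposition 6.** If U has w linearly independent relations, then

$$w(b-nk+w)\le |U|.$$

Theorem 1 follows at once, because the relations form a space of dimension nk−ℓ.

*Proof.* Assume w ≥ 1 and put s = k+w. Let **f** be the column (f₁,…,f_k)ᵀ. There are matrices C₁,…,Cₙ ∈ K^{w×k} such that the i-th relation consists of the i-th entries of C₁**f**,…,Cₙ**f**.

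For nonzero x in the algebraic closure of K, set C(x) = C_j if x ∈ I_j, and C(x) = 0 if x lies in no block. Define a column of w rational functions by

$$\mathbf R(t)=\sum_x\frac{x\,C(x)\mathbf f(x)}{t-x},$$

and let

$$W=\operatorname{Cas}(f_1,\dots,f_k,R_1,\dots,R_w).$$

**Step 1: W is nonzero.** Suppose a linear combination of the R_i vanishes, and let (u₁,…,uₙ) be the same combination of the relations. Taking residues shows that u_j vanishes on the c points of I_j. Hence every u_j is zero, and the combination is trivial.

The R_i vanish at infinity and the f_i are polynomials, so all s functions are independent.

Multiply them by P(t) = ∏_{0≤e<nc}(t−qᵉ). This gives independent polynomials of degree less than (n+1)c, and it multiplies W by ∏_m P(qᵐt). Lemma 5 now shows that W ≠ 0.

**Step 2: the degree of W.** In the expansion of **R** at infinity, the coefficient of t⁻ⁱ is Σ_x xⁱC(x)**f**(x). By (1), it vanishes for 1 ≤ i ≤ b. So the span of the R_i has a basis with distinct degrees, all at most −b−1. Dilation preserves degrees, so

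$$\deg W\le |U|+\binom k2-wb-\binom{w+1}2. \tag{3}$$

**Step 3: the order at zero.** All s functions are regular at 0. Choosing a basis of their span with distinct orders gives

$$\operatorname{ord}_0W\ge\binom s2. \tag{4}$$

**Step 4: the poles.** Fix y ≠ 0 in the algebraic closure. Column m of the matrix defining W has upper part **f**(qᵐt). Its lower part is

$$\mathbf R(q^mt)=\frac{y}{t-y}\,C(q^my)\,\mathbf f(q^my)+(\text{regular at }y).$$

Put m₀ = ⌊s/2⌋. Multiply the upper k rows on the left by (y/(t−y))·C(q^{m₀}y), and subtract the result from the lower w rows. This does not change W.

The new matrix has at most a simple pole at y. Its residue is zero in the upper rows. In the lower rows, column m of the residue is

$$y\,\big(C(q^my)-C(q^{m_0}y)\big)\,\mathbf f(q^my).$$

For 1 ≤ h < s, define the w×k matrix J_h = C(qʰy) − C(qʰ⁻¹y). Then

$$C(q^my)-C(q^{m_0}y)=\sum_{m_0<h\le m}J_h-\sum_{m<h\le m_0}J_h .$$

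So the residue is a sum of one matrix for each h, and that matrix has J_h as a left factor.

- If h > m₀, it is supported on the s−h columns with m ≥ h.
- If h ≤ m₀, it is supported on the h columns with m < h.

In both cases its rank is at most min(k, w, h, s−h). Moreover, J_h = 0 unless qʰy is one of the n+1 block boundaries a_j = q^{jc}, 0 ≤ j ≤ n.

If a matrix has a simple pole with residue of rank ν, its determinant has a pole of order at most ν. Indeed, constant column operations confine the pole to ν columns. Therefore

$$-\operatorname{ord}_yW\le\sum_{h:\ q^hy\in\{a_0,\dots,a_n\}}\min(k,w,h,s-h).$$

Each h occurs for exactly n+1 values of y. Also, min(k,w,h,s−h) counts the pairs (i,i′) with 1 ≤ i ≤ k, 1 ≤ i′ ≤ w and i+i′−1 = h. Its sum over h is therefore kw. Hence

$$\sum_{y\ne0}\operatorname{ord}_yW\ge-(n+1)kw. \tag{5}$$

**Step 5: conclusion.** The degree of a nonzero rational function is the sum of its orders at all finite points. Combining (3), (4) and (5) gives

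$$\binom k2+\binom w2+kw-(n+1)kw\ \le\ |U|+\binom k2-wb-\binom{w+1}2 .$$

This simplifies to w² + wb − nkw ≤ |U|. ∎

## 3. Optimality

*Proof of Theorem 2.* Fix k ≥ 1. Let ℓ be the minimum of dim X(U) over the Grassmannian Gr of k-dimensional subspaces of Kᶜ, and put γ = (nk−ℓ)(b−ℓ). The set

$$Z=\{U\in\mathrm{Gr}:\dim X(U)\le\ell\}$$

is closed and nonempty. We first show that

$$\dim Z\le k(c-k)-\gamma. \tag{6}$$

For a basis f₁,…,f_k of U, the coefficients of the polynomial Cas(f₁,…,f_k) are linear forms in the Plücker coordinates of U. By Lemma 5, its degree is exactly |U| + k(k−1)/2.

Let m = dim Z. A projective variety of dimension m meets the intersection of any m hyperplanes. So, for some U ∈ Z, the top m possible coefficients of this polynomial vanish. For that U we have |U| ≤ k(c−k)−m. Proposition 6 gives γ ≤ |U|, which proves (6).

Now let 𝓜 be the affine space of all tuples Y, and consider the closed set

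$$\mathcal Z=\{(U,Y)\in\mathrm{Gr}\times\mathcal M:\dim Y(U)\le\ell\}.$$

For fixed U, restriction is a surjective linear map 𝓜 → Hom(Uⁿ,Kᵇ). The maps of rank at most ℓ form an irreducible variety of codimension γ. So the fibre of 𝒵 over U is irreducible of codimension γ in 𝓜.

The connected group GL_c permutes these fibres transitively. Hence 𝒵 is irreducible, and

$$\dim\mathcal Z=\dim\mathcal M+k(c-k)-\gamma.$$

The projection 𝒵 → 𝓜 has closed image because Gr is projective. Its fibre over X is the nonempty set Z. By the theorem on fibre dimensions and (6), the image has dimension at least

$$\dim\mathcal Z-\dim Z\ge\dim\mathcal M.$$

The projection is therefore surjective. Thus every Y has a k-dimensional subspace U with dim Y(U) ≤ ℓ. ∎

## 4. Proof of Corollary 3

(a) Suppose 1 ≤ k ≤ ηc and ℓ < βk. Then ℓ < c, and Theorem 1 gives

$$n\le\frac\ell k+\frac{c-k}{c-\ell}<\beta+\frac{1-k/c}{1-\beta k/c}\le\beta+\frac{1-\eta}{1-\beta\eta}.$$

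This contradicts the hypothesis.

(b) Since ℓ ≤ nk, Theorem 1 gives (nk−ℓ)(b−nk) ≤ kc.

(c) Let 𝓡(U) ⊆ Uⁿ be the F₀-space of relations. We must show that

$$\mu:=\frac{\dim\mathcal R(U)}{\dim U}\le\frac{c}{b-nk}.$$

Replace U by a nonzero subspace that maximizes μ. This cannot decrease the left side or increase the right side.

For F-subspaces V of F⊗_{F₀}U, put

$$\theta(V)=\dim_F\big((F\otimes\mathcal R(U))\cap V^n\big)-\mu\dim_FV.$$

We have θ(V+V′) + θ(V∩V′) ≥ θ(V) + θ(V′). So θ has a unique largest maximizer. This maximizer is Galois invariant, hence equals F⊗U′ for some U′ ⊆ U. By the choice of U, it follows that θ ≤ 0 everywhere.

Take V to be the kernel of the map from F⊗U onto the F-span FU, and let k′ = dim_F FU ≤ k. The image of F⊗𝓡(U) consists of relations on FU. Its dimension is at least μk − μ dim V = μk′. Applying (b) to FU gives

$$\mu\le \frac{c}{b-nk'}\le\frac{c}{b-nk}.\qquad∎$$

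## 5. Noncommutative and partially commutative rank

### Coefficients in a division algebra

**Lemma 7.** Let 𝔻 be a finite-dimensional division algebra over a field K ⊇ F. Let n ≥ 2 and B₁,…,Bₙ ∈ M_N(𝔻). Suppose that dim ΣB_jV ≥ dim V for every right subspace V ⊆ 𝔻ᴺ. If b−c > (n−2)N, then ΣB_j⊗X_j is injective.

*Proof.* We first check that Proposition 6 holds for left 𝔻-subspaces of 𝔻[t]_{<c}, where t is central.

Form the same s×s matrix. Replace each entry by a δ×δ block using the regular representation of 𝔻, where δ = dim_K 𝔻, and let W ∈ K(t) be the determinant. Bases with distinct degrees or orders still exist, by Gaussian elimination over 𝔻.

In Step 1, the leading coefficients become invertible blocks and the Vandermonde matrix is tensored with I_δ. So W ≠ 0. In Steps 2–4, each row and column becomes δ rows or columns. The bounds (3), (4) and (5) are therefore all multiplied by δ, and the conclusion is unchanged.

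Now regard a nonzero kernel vector as a column **g** of N polynomials in 𝔻[t]_{<c}. Let U be their left span, with basis column **f** of length k ≤ N. Then **g** = P**f**, where P ∈ 𝔻^{N×k} has rank k.

Each row of [B₁P | ⋯ | BₙP] gives a relation on U. By hypothesis, this matrix has rank at least k. Proposition 6 with w = k gives b−nk+k ≤ c−k. Thus b−c ≤ (n−2)N, a contradiction. ∎

Take n, N, d as in Theorem 4. Apply construction (1) with n+1 maps, b = d and c = d−nN. The map X_{n+1} is injective, since it is a product of injective Vandermonde matrices. Append columns to make it an invertible d×d matrix Q, and set

$$H_j=Q^{-1}[\,X_j\mid0\,]\in M_d(F),\qquad 1\le j\le n.$$

Suppose B₀,…,Bₙ ∈ M_{N′}(𝔻), with 1 ≤ N′ ≤ N, satisfy the subspace hypothesis of Lemma 7. Then B₀⊗X_{n+1} + ΣB_j⊗X_j is injective, so

$$\operatorname{rank}_{\mathbb D}\Big(B_0\otimes I+\sum_jB_j\otimes H_j\Big)\ge N'c>(N'-1)d. \tag{7}$$

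The dimension d does not depend on 𝔻. This is what keeps the exponent linear in r.

### Rounding

We use the standard lift into a symbol algebra [IQS, OAI]. Let K be algebraically closed, let e be nonzero in K, and let ζ be a primitive e-th root of unity. Index rows and columns by 0,…,e−1, and write [·] for reduction modulo e into this range. For Y ∈ M_e(K), define its *lift* by

$$Y^*_{u,v}=\frac{\tau^{[u-v]}}{e}\sum_{i,m=0}^{e-1}\alpha^i\,\zeta^{[i(u-m)]}\,Y_{m,[m-u+v]}. \tag{8}$$

At α = τ = 1 this equals Y. It is a polynomial in αT and τS, where T = diag(ζᵘ) and S is the cyclic shift.

Given a substitution whose sizes e_i are nonzero in K, lift its i-th factor using fresh variables α_i and τ_i. The matrices α_iT_i and τ_iS_i commute up to nonzero scalars, and their ordered monomials are linearly independent. Comparing leading monomials shows that they generate a domain.

This domain is finite over the central subring generated by the α_i^{e_i} and τ_i^{e_i}. Inverting the nonzero elements of that subring therefore gives a finite-dimensional division algebra of E×E matrices.

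By Gaussian elimination, a matrix of rank ν over this algebra has ordinary rank νE. So after lifting, rank/E is an integer. By specialization, it is at least its value before lifting.

### Proof of Theorem 4

Define G_j by applying (8) to H_j, with e = d and with the variable z in place of ζ. By the definition of ρ, the rank in the theorem is at most ρ(A)dʳ. It suffices to prove the reverse inequality at z = ζ.

We may enlarge K and assume it is algebraically closed. We may also assume ρ(A) > 0.

Choose a substitution with rank/E > ⌈ρ(A)⌉−1. In characteristic p, we may take all its sizes prime to p. To do so, replace each matrix by the direct sum of m copies of it and a 1×1 zero block, where m is a large multiple of p.

Lifting this substitution shows that ρ(A) is an integer and is attained over a division algebra. Hence some N′×N′ submatrix of A, with N′ = ρ(A), is invertible under the lifted substitution. We restrict to that submatrix.

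We now replace the r factors one at a time by lifts of H, preserving invertibility. At step i, the lifts in the other factors lie in a division algebra 𝔻 of E′×E′ matrices, where E′ is the product of their sizes. Substituting them leaves a linear matrix

$$B_0+\sum_jB_jx_{ij}$$

over 𝔻 that has an invertible evaluation.

Its coefficients satisfy the subspace hypothesis of Lemma 7. Otherwise, after changing bases over 𝔻, they would share a zero block whose side lengths sum to more than N′. That would make every evaluation singular.

By (7), substituting H gives ordinary rank greater than (N′−1)dE′. After lifting H, the rank is a multiple of dE′, so it is full. After r steps, the main assertion is proved.

(a) A nonzero minor of order ρ(A)d has degree less than Nd² in each of its three variables. It is therefore nonzero somewhere on Σ³.

(b) A nonzero minor of order ρ(A)dʳ has total degree less than 3Nd^{r+1} in its 2r+1 variables. The multiplicity Schwartz–Zippel lemma [DKSS] states that a nonzero polynomial of total degree D has average vanishing multiplicity at most D/|Σ| on a grid Σᵐ.

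Take |Σ| = 3Nd. At some point of Σ^{2r+1}, the minor has multiplicity less than dʳ. The multiplicity of a determinant at a point is at least the corank of the matrix there. So the evaluation of A at that point has rank greater than (ρ(A)−1)dʳ.

Thus ρ(A) is the maximum of ⌈rank/dʳ⌉ over the grid. Finding it takes (3Nd)^{2r+1} rank computations on matrices of order Ndʳ. ∎
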